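\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\SW}{\mathcal{SW}}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\PD}{PD}

\title{Branched Covers and Exotic Orientable Surface Links in the 4-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many closed orientable surfaces in the 4-sphere which are topologically isotopic but pairwise smoothly inequivalent. Each has two components, one of which is a fixed spun 2-knot. The surfaces agree outside a 4-ball, inside which they are satellites of knotted copies of the Hopf annulus. We distinguish them by relating their irregular branched covers to knot surgeries on a symplectic 4-manifold. The same construction gives exotic connected orientable surfaces in a connected sum of two copies of $S^1\times S^3$, and exotic orientable surfaces in the 4-ball bounded by an unlink.
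\end{abstract}

\maketitle

\section{Introduction}

Two smooth surfaces in a 4-manifold form an \emph{exotic pair} if they are ambiently isotopic through homeomorphisms but not through diffeomorphisms. The first examples were closed and non-orientable, and they lay in the 4-sphere.

\begin{theorem}[Finashin--Kreck--Viro, \cite{FKV}]
There are infinitely many smooth surfaces in $S^4$, each a connected sum of ten projective planes, which are ambiently homeomorphic but pairwise not ambiently diffeomorphic.
\end{theorem}

Non-orientable examples now include the projective plane itself \cite{Miy}. For orientable surfaces, progress has come from changing the ambient manifold. Rim surgery and its twisted variants produce exotic surfaces in many closed 4-manifolds with $b^+>0$ \cite{FS97,Kim,KR}. In the 4-ball there are exotic orientable surfaces with boundary, both connected \cite{JMZ,Hay} and disconnected \cite{HKKMPS}. Satellite operations turn one such pair into many \cite{Guth,GHKP}. Cohen and Guth \cite{CG} showed that, for $(1,1)$-satellites and for splices, the cobordism maps which detect these pairs can be computed by counting triangles between immersed curves; see also \cite{GK}.

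The examples in the 4-ball are bounded by nontrivial links, and the obstructions depend on this. Indeed, the link Floer cobordism maps of a closed connected surface in $S^4$ do not see how it is embedded \cite{Zem}. The basic question behind this body of work is whether $S^4$ contains an exotic pair of closed \emph{orientable} surfaces. To our knowledge it has remained open even when the surfaces are allowed to be disconnected. Our main result answers it for surfaces with two components.

\begin{theorem}\label{thm:main}
For every sufficiently large $g$ there are a smooth 2-knot $\cK\subset S^4$, a ball $B\subset S^4\sm\cK$, and smooth, closed, connected, oriented surfaces $F_1,F_2,\dots\subset S^4\sm\cK$ of genus $g$ with the following properties.
\begin{enumerate}
\item The links $F_j\cup\cK$ agree outside $B$, and any two are related by a topological ambient isotopy supported in $B$.
\item The exteriors of the links $F_j\cup\cK$ are pairwise non-diffeomorphic. In particular, no two of these links are smoothly isotopic.
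\end{enumerate}
\end{theorem}

\begin{remark}
We do not settle the case of connected surfaces in $S^4$. The knot $\cK$, which is a spun torus knot, is essential to the proof; see Remark~\ref{rem:connected}.
\end{remark}

The surfaces are distinguished by the Seiberg--Witten invariants of branched covers. There are two difficulties in arranging this. First, a simple cover of $S^4$ branched along an orientable surface has signature zero, which excludes the elliptic surfaces used in the non-orientable case. Second, the natural maps from symplectic 4-manifolds to $S^4$ have singular branch sets. The following example shows how we deal with the singularities.

\begin{example}
Let $\Sigma$ be a hyperelliptic curve. The product $\Sigma\times\Sigma$ is a branched cover of $S^2\times S^2$, which is in turn a double cover of $S^4$. The branch set in $S^4$ consists of a torus and a collection of spheres, and the spheres cross in double points of both signs.

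Delete small balls about a positive and a negative double point, and glue the two boundary spheres together by a reflection. The Hopf links cut out by the branch set match up, as do the covers over them. Both double points disappear and the branch surface stays oriented. The price is that the base and the cover acquire summands $S^1\times S^3$.

Upstairs these summands are harmless, since they do not affect the genus of embedded surfaces. Downstairs they take us out of $S^4$. However, the complement of a fiber of a spun fibered knot is an open subset of $S^4$ which is diffeomorphic to $\#^k(S^1\times S^3)$ minus a graph. A surface misses a graph by general position, so it can be carried back into $S^4$, at the cost of one additional component.
\end{example}

Without the 2-knot, the construction gives connected examples in a manifold with no second homology.

\begin{theorem}\label{thm:two-handles}
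For every sufficiently large $g$, the manifold $\#^2(S^1\times S^3)$ contains infinitely many smooth, closed, connected, oriented surfaces of genus $g$ which are topologically isotopic, and no two of which are related by a diffeomorphism.
\end{theorem}

Returning to surfaces with boundary, we find that a nontrivial boundary link is not needed.

\begin{corollary}\label{cor:ball}
The two-component unlink bounds infinitely many smooth orientable surfaces in $B^4$, without closed components, which are topologically isotopic rel boundary but pairwise not smoothly isotopic rel boundary.
\end{corollary}

Several ingredients come from earlier work. Piergallini \cite{Pie} and Iori--Piergallini \cite{IP} remove singularities of branch surfaces in pairs. They keep the base equal to $S^4$, and their surfaces may be non-orientable. Our local modification is a satellite of Kim's twist rim surgery, and the $h$-cobordism showing that it is topologically trivial follows his argument \cite{Kim}. Detecting rim surgery in a fiber sum is due to Fintushel and Stern \cite{FS97}. We reach signature zero by using the negative self-intersection of the diagonal in $\Sigma\times\Sigma$, as in the examples of Atiyah and Kodaira \cite{Ati,Kod}. Minimal genus in a noncompact cover is used as a smooth invariant in \cite{Gom17,DHHRS}.

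\subsection*{Notation}
Manifolds are smooth and oriented unless we say otherwise. We write $X_k=\#^k(S^1\times S^3)$, with $X_0=S^4$. A closed tubular neighborhood of $S$ is denoted by $\nu S$. The Alexander polynomial $\Delta_K$ is always symmetrized.

\section{Background}

\subsection{Branched covers}

\begin{definition}
Let $M$ and $X$ be closed connected 4-manifolds. A smooth map $p\colon M\to X$ is a \emph{normal crossing cover} if near each point of $M$ it has the form
\[
(z,w)\mapsto(z^a,w^b),\qquad a,b\in\{1,2\},
\]
in orientation preserving charts modeled on $\C^2$. Points with $a=b=2$ are called \emph{crossings}.
\end{definition}

The critical set $R$ of $p$ is a closed immersed surface whose transverse double points are the crossings. Components and orientations of $R$ are those of the immersed surface, and $e(R)$ denotes its normal Euler number. An orientation of $R$ gives each crossing a sign. If there are no crossings, then $p|_R$ is an immersion. Its normal Euler number is $2e(R)$, because $p$ has degree two on the normal circles of $R$.

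We call $p$ \emph{simple} if it has no crossings and $p|_R$ is injective. The \emph{branch surface} $F=p(R)$ is then embedded. More generally, let $F$ be a closed surface in a connected, possibly open, 4-manifold $W$. Every transitive homomorphism $\pi_1(W\sm F)\to S_d$ taking meridians to transpositions determines a $d$-fold simple cover of $W$ branched along $F$. Its total space is well defined up to orientation preserving diffeomorphism, and all connected simple covers arise in this way.

\subsection{Seiberg--Witten invariants and minimal genus}

For a closed 4-manifold $Z$ with $b^+(Z)>1$, let
\[
\SW_Z\in\Z[H^2(Z;\Z)/\mathrm{torsion}]
\]
be the sum of the numerical Seiberg--Witten invariants of its $\mathrm{Spin}^c$ structures, each weighted by its first Chern class. A class with nonzero coefficient is called \emph{basic}. We use three results.

\begin{enumerate}
\item[(SW1)] If $Z$ is symplectic, then $\SW_Z\neq0$. In fact the canonical class has coefficient $\pm1$ \cite{Tau94,Tau95}.

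\item[(SW2)] If $c$ is basic and $P\subset Z$ is a closed connected surface of genus $g(P)\geq1$ with $P\cdot P\geq0$, then $|\langle c,[P]\rangle|+P\cdot P\leq2g(P)-2$ \cite{KM,MST}.

\item[(SW3)] Let $T\subset Z$ be a torus with trivial normal bundle whose homology class is not torsion. Let $Z_K$ be obtained by \emph{knot surgery}: replace $\nu T$ by $S^1\times(S^3\sm\Int\nu K)$, gluing the longitude of $K$ to the meridian of $T$. Then $Z_K$ has the same homology and intersection form as $Z$, and
\[
\SW_{Z_K}=\pm\SW_Z\cdot\Delta_K(t^2),
\]
where $t$ is the element of the group ring corresponding to $\PD[T]$.
\end{enumerate}

The formula in (SW3) is due to Fintushel and Stern \cite{FS98}. In the generality stated here it follows from Taubes's product formula along essential 3-tori \cite{Tau01} together with the Meng--Taubes theorem \cite{MT}.

Our covers will be noncompact, so we use these results through the following invariants.

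\begin{definition}
For a 4-manifold $Z$, let $G(Z)$ be the least integer $G\geq1$ such that $H_2(Z;\Q)$ is spanned by closed connected embedded surfaces with genus at most $G$ and nonnegative self-intersection. Set $G(Z)=\infty$ if there is no such integer.

For a closed surface $F\subset W$, let $G_d(W,F)$ be the supremum of the finite values of $G(Z)$, as $Z$ ranges over the connected $d$-fold simple covers of $W$ branched along $F$. Set $G_d(W,F)=0$ if there are no such values.
\end{definition}

If $H_2(Z;\Q)$ is finite dimensional and contains a class of positive square, then it is spanned by such classes, and so $G(Z)<\infty$. The number $G_d(W,F)$ depends only on the pair $(W,F)$ up to orientation preserving diffeomorphism. If $\pi_1(W\sm F)$ is finitely generated, then there are only finitely many $d$-fold covers, and so $G_d(W,F)<\infty$.

\section{Branched Covers and Necks}

\subsection{Removing singularities}

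Let $p\colon M\to X$ be a normal crossing cover with oriented critical surface $R$. We will modify $p$ in two ways.

Let $D\subset X$ be a closed ball, let $V$ be a component of $p^{-1}(D)$, and let $\psi$ be a diffeomorphism of $X$ supported in $\Int D$. The map which equals $\psi\circ p$ on $V$ and $p$ elsewhere is again a normal crossing cover, with the same degree and the same critical surface. We call this modification a \emph{slide}.

For the second modification, we say that a point $y\in X$ has
\begin{itemize}
\item \emph{type $0$} if $p^{-1}(y)\cap R$ is empty;
\item \emph{type $1$} if $p^{-1}(y)\cap R$ is a single point which is not a crossing;
\item \emph{type $2$} if $p^{-1}(y)\cap R$ consists of two points, neither a crossing, and the two sheets of $p|_R$ through $y$ are transverse;
\item \emph{type $\times$} if $p^{-1}(y)\cap R$ is a single crossing.
\end{itemize}
Points of types $2$ and $\times$ have signs. Two distinct points are \emph{opposite} if they have the same type and, when they have signs, their signs differ.

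\begin{lemma}\label{lem:neck}
Suppose that $y,y'\in X$ are opposite, and let $c=|p^{-1}(y)|$. By changing $p$ over arbitrarily small neighborhoods of $y$ and $y'$, we obtain a normal crossing cover
\[
M\# X_c\longrightarrow X\# X_1.
\]
Its critical surface is oriented and has Euler number $e(R)$. It is obtained from $R$ by deleting the disks lying over these neighborhoods and joining the resulting circles in pairs by annuli. There are no crossings over the new neck. Unless $y$ has type $\times$, every point of the neck has type $0$ or $1$.
\end{lemma}

\begin{proof}
We first choose a single oriented chart $(u,v)$ centered at $y$ with respect to which $p$ has the form $(z^a,w^b)$ near every point of $p^{-1}(y)$. For types $0$, $1$ and $\times$, at most one preimage is critical, so such a chart exists by definition. For type $2$, take a chart in which the two sheets of $p(R)$ are the coordinate axes. By uniqueness of tubular neighborhoods, two slides, each preserving its own sheet, put the critical preimages into the forms $(z^2,w)$ and $(z,w^2)$. Do the same at $y'$.

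Exchanging the two coordinates, or conjugating both of them, preserves the orientation and the set of normal forms. Hence, unless the type is $0$, we may assume that at both points the axis $\{v=0\}$ is a sheet of $p(R)$ carrying its complex orientation. For types $2$ and $\times$, the other axis $\{u=0\}$ then has its complex orientation at the positive point and the opposite orientation at the negative point.

Let $D$ and $D'$ be round coordinate balls of the same small radius about $y$ and $y'$. Each of their preimages is a union of $c$ balls. Since the types and the total degrees agree, we can match these balls so that matched balls have the same normal form. The orientation reversing map
\[
\phi\colon D\to D',\qquad \phi(u,v)=(\bar u,v),
\]
lifts on each matched pair to $\widetilde\phi(z,w)=(\bar z,w)$. By our choice of coordinates, $\widetilde\phi$ reverses the given orientation on every sheet of $R$.

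Delete the interiors of $D$, $D'$ and their preimages, and glue the boundaries by $\phi$ and $\widetilde\phi$. The radial scaling $(u,v)\mapsto(su,sv)$ lifts to $(z,w)\mapsto(s^{1/a}z,s^{1/b}w)$, which supplies compatible collars. We obtain a normal crossing cover $M\#X_c\to X\#X_1$. Over the neck it is the product of an interval with a cover of $S^3$ branched along a sublink of the Hopf link. The orientations of $R$ agree across the neck because $\widetilde\phi$ reverses them.

Finally, compute $e(R)$ using a normal vector field which points in the positive real coordinate direction near each deleted disk. This field is preserved by $\widetilde\phi$, so it extends over the new annuli without zeros. Thus the Euler number is unchanged.
\end{proof}

We refer to this modification as \emph{adding a neck} at $y$ and $y'$.

\begin{proposition}\label{prop:desing}
Let $p\colon M\to S^4$ be a normal crossing cover whose critical surface $R$ is nonempty and oriented, satisfies $e(R)=0$, and has equally many positive and negative crossings. Let $B\subset S^4$ be a closed ball. Suppose that all points near $B$ have type $0$ or $1$, and that no component of $R$ is mapped into $B$.

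Then for every sufficiently large $g$ there are an even integer $k\geq2$, an integer $n\geq0$, and a simple cover
\[
p'\colon M\#X_n\longrightarrow X_k
\]
of the same degree as $p$, whose branch surface is connected, oriented, and of genus $g$. The connected sums are taken away from $p^{-1}(B)$ and $B$, and $p'=p$ over $B$.
\end{proposition}

\begin{proof}
All modifications will be supported outside $B$, and we continue to write $p$ and $R$ after each one.

Let $x$ be a crossing. Slide the component containing $x$ of the preimage of a small ball about $p(x)$. The image of the rest of $R$ is nowhere dense, so we can move $p(x)$ off it. Then $p(x)$ has type $\times$. Treat the crossings one at a time, with supports avoiding the images of those already treated. Now pair positive with negative crossings and add a neck for each pair. By Lemma~\ref{lem:neck}, the new cover has no crossings, and its critical surface is oriented with Euler number zero. Its base is $X_l$ for some $l$.

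The map $p|_R$ is now an immersion, and we make it generic by small slides. Each point of $R$ lies in a component $V$ of the preimage of a small ball such that $p|_{R\cap V}$ is injective. Slides on $V$ move the image of that point in any direction, while fixing the images of the other points of $R$ in the same fiber. By compactness and parametric transversality, finitely many slides make $p|_R$ an immersion with only transverse double points. No change is needed near $B$, where $p|_R$ is already injective.

The normal Euler number of $p|_R$ is $2e(R)=0$. The homological self-intersection of $p(R)$ is this Euler number plus twice the signed number of double points, and it vanishes since $H_2(X_l)=0$. Hence there are equally many positive and negative points of type $2$. Pair them and add necks. The cover is now simple, with oriented branch surface.

A neck at two points of type $1$ attaches an oriented tube to the branch surface. Using such necks, we make the surface connected and then raise its genus to any larger value. A neck at two points of type $0$ leaves the surface unchanged, and we use these to make $k$ even and at least two.
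\end{proof}

\subsection{A symplectic cover of the 4-sphere}\label{sec:model}

Let $\Sigma$ be a Riemann surface of genus four with a double cover $h\colon\Sigma\to\mathbb{CP}^1$, branched at ten points off the unit circle. Reflection in the unit circle, applied to both factors, is an orientation preserving involution of $\mathbb{CP}^1\times\mathbb{CP}^1$ with fixed set $S^1\times S^1$. The quotient is $S^4$, seen as the double of $D^2\times D^2$. Write $q$ for the quotient map, and set
\[
M_0=\Sigma\times\Sigma,\qquad p_0=q\circ(h\times h)\colon M_0\to S^4.
\]

This is a normal crossing cover of degree $8$. Its critical surface $R_0$ consists of ten vertical curves, ten horizontal curves, and the tori in $h^{-1}(S^1)\times h^{-1}(S^1)$. Every component has trivial normal bundle. The crossings are the points where vertical and horizontal curves meet. Give five of the vertical curves their complex orientation and the other five the opposite orientation, and orient the remaining components arbitrarily. The signed number of crossings is then zero.

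Choose distinct points $a,b\in\Sigma$ with $(a,b)\notin R_0$. The diagonal and the curves $\{a\}\times\Sigma$ and $\Sigma\times\{b\}$ meet pairwise, in a total of three positive transverse points. Smoothing these points gives a connected symplectic surface $C\subset M_0$. The diagonal has self-intersection $\chi(\Sigma)=-6$, so
\[
C\cdot C=-6+2\cdot3=0.
\]

Choose coordinate balls $B_0\subset\Int B_0^+$ about $(a,b)$, so small that $B_0^+$ is a component of $p_0^{-1}(p_0(B_0^+))$ on which $p_0$ is an embedding. We perform the smoothing so close to the double point that $C\cap B_0$ is the \emph{Hopf annulus}
\[
S=\{xy=\varepsilon\}\cap B_0.
\]
By a smooth isotopy outside $B_0^+$, make $C$ transverse to $R_0$ and disjoint from its crossings. By a further isotopy, arrange that $C=\{w=0\}$ near each point of $C\cap R_0$, in coordinates in which $p_0(z,w)=(z^2,w)$. These isotopies do not change the diffeomorphism type of $(M_0,C)$.

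Fix a thin neighborhood $\nu C=C\times D^2$ meeting $B_0$ in $\nu S=S\times D^2$. Let $C_\pm=C\times\{\pm\frac12\}$. We may assume that these parallel copies also have the form $\{w=\text{constant}\}$ near $R_0$. Orient $C_+$ like $C$ and $C_-$ oppositely. Let $A\to D^2$ be the double cover branched at $\pm\frac12$, so that $A$ is an annulus. Define
\begin{equation}\label{eq:M}
M=(M_0\sm\Int\nu C)\cup(C\times A)\cup(M_0\sm\Int\nu C),
\end{equation}
with its natural double covering map $\pi\colon M\to M_0$, branched along $C_+\cup C_-$.

The manifold $M$ is the fiber sum of two copies of $M_0$ along $C$, so it is symplectic \cite{Gom95}. Every class in $H_2(M_0)$ orthogonal to $[C]$ is represented in the complement of $\nu C$. Hence $b^+(M)\geq b^+(M_0)-1=32$.

\begin{proposition}\label{prop:model}
There are a normal crossing cover $p\colon M\to S^4$ of degree $16$ and a ball $B\subset S^4$ satisfying the hypotheses of Proposition~\ref{prop:desing}. Moreover, $B$ can be identified with $B_0$ in such a way that the cover over $B$ is the disjoint union of $\pi\colon\pi^{-1}(B_0)\to B_0$ and $14$ unbranched copies of $B$.
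\end{proposition}

\begin{proof}
Consider $p_1=p_0\circ\pi$. Over a point of $C_\pm\cap R_0$, the map $\pi$ is branched in the coordinate $w$ and $p_0$ is branched in the coordinate $z$. Thus $p_1$ has a crossing there. Near any other point at most one of the two maps is branched. So $p_1$ is a normal crossing cover, with critical surface
\[
R=\pi^{-1}(R_0)\cup\pi^{-1}(C_+)\cup\pi^{-1}(C_-).
\]
The orientations chosen above induce an orientation of $R$.

The normal bundle of $\pi^{-1}(R_0)$ is pulled back from that of $R_0$. The other two components have the form $C\times\{\mathrm{pt}\}\subset C\times A$. All these normal bundles are trivial, so $e(R)=0$.

Each crossing of $p_0$ has two preimages in $M$, with the same sign as itself, so these contribute zero to the signed number of crossings. The remaining crossings contribute $([C_+]+[C_-])\cdot[R_0]=0$.

Finally, $V=\pi^{-1}(B_0^+)$ is a component of the preimage of the ball $p_0(B_0^+)$. The image under $p_1$ of the closure of $R\sm V$ is compact and nowhere dense. Choose a diffeomorphism $\psi$, supported in the interior of $p_0(B_0^+)$, which moves $p_0(B_0)$ off this image. Let $p$ be the result of sliding $V$ by $\psi$, and set $B=\psi(p_0(B_0))$. The only critical points over a neighborhood of $B$ lie in $V$, and $p$ is injective on $R\cap V$. The cover over $B$ therefore has the stated form. Its branch set consists of two properly embedded annuli, so no component of $R$ is mapped into $B$.
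\end{proof}

For the rest of the paper, fix a sufficiently large $g\geq2$. Propositions~\ref{prop:desing} and~\ref{prop:model} give a simple cover
\begin{equation}\label{eq:cover}
p'\colon M\#X_n\longrightarrow X_k
\end{equation}
of degree $16$, with $k\geq2$ even, branched along a connected oriented surface $F$ of genus $g$. The surface $F$ meets the ball $B$ in the two parallel annuli $S\times\{\pm\frac12\}\subset\nu S$.

\section{Rim Surgery and Satellites}

\subsection{Topological isotopies}

Let $E=B\sm\Int\nu S$. The annulus $S$ is the Milnor fiber of a node, so it is isotopic to a connected Seifert surface pushed into $B$. Hence $\pi_1(E)\cong\Z$, generated by a meridian $\mu$.

Let $\gamma$ be the core circle of $S$. Choose a neighborhood $N=S^1\times B^3\subset\Int B$ of $\gamma$ meeting $\nu S$ in $S^1\times(I\times D^2)$, where $I$ is a diameter of $B^3$. Let $s=S^1\times\{\mathrm{pt}\}$ be a circle in $\partial N\cap E$. Rotating $B^3$ about $I$ as we travel around $S^1$ changes the class of $s$ by an arbitrary multiple of $\mu$. We choose the product structure on $N$ so that
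\begin{equation}\label{eq:twist}
s=\mu\quad\text{in }\pi_1(E).
\end{equation}

Given a knot $K$, re-embed $I\times D^2$ in $B^3$ by tying it into $K$ with the zero framing, keeping its ends fixed. Taking the product with $S^1$ and extending by the inclusion gives an embedding $\iota_K\colon\nu S\to B$. Define
\[
F_K=(F\sm B)\cup\iota_K(F\cap B),\qquad E_K=B\sm\Int\iota_K(\nu S).
\]
Thus $\iota_K(S)$ is a twist rim surgery on $S$, and $F_K\cap B$ is its two-component parallel. We identify $\partial E_K$ with $\partial E$ using $\iota_K$ and the identity of $\partial B$.

\begin{proposition}\label{prop:top}
If $K$ is smoothly slice, then $F_K$ and $F$ are related by a topological ambient isotopy supported in $B$.
\end{proposition}

\begin{proof}
Let $Q_U$ and $Q_K$ be the exteriors in $B^3$ of the straight and the knotted copies of $I\times D^2$. Let $E'$ be the closure of $E\sm N$. Then
\[
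E=E'\cup(S^1\times Q_U),\qquad E_K=E'\cup(S^1\times Q_K).
\]
In each case the pieces meet along the product of $S^1$ with an annulus, whose fundamental group is generated by $s$ and $\mu$. Since $Q_U$ is a collar on this annulus, the inclusion $E'\subset E$ is a homotopy equivalence.

Choose a concordance rel endpoints between the two arcs, and let $Q\subset B^3\times[0,1]$ be its exterior. This is an integral homology cobordism rel boundary from $Q_U$ to $Q_K$, and $\pi_1(Q)$ is normally generated by $\mu$. The zero framings extend across the concordance. Consequently
\[
W=(E'\times[0,1])\cup(S^1\times Q)
\]
is a cobordism rel boundary from $E$ to $E_K$, and the product structure on its side induces our identification of $\partial E$ with $\partial E_K$.

By \eqref{eq:twist}, we have $s=\mu$ in $\pi_1(W)$. Since $s$ commutes with $\pi_1(Q)$, the image of $\pi_1(Q)$ is normally generated by the central element $\mu$, and so is cyclic. Van Kampen's theorem shows that $\pi_1(W)$ is generated by $\mu$. It is infinite, because sending both $s$ and $\mu$ to $1$ defines a homomorphism to $\Z$. The same argument gives $\pi_1(E_K)\cong\Z$. Thus both ends of $W$ include by isomorphisms on $\pi_1$.

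Let $\Lambda=\Z[\tau^{\pm1}]$ be the group ring of $\pi_1(W)$, with $\tau$ corresponding to $\mu$. By excision,
\[
H_*(W,E;\Lambda)\cong H_*(S^1\times Q,\,S^1\times Q_U;\Lambda).
\]
Both $s$ and $\mu$ act as $\tau$. The right side is therefore the homology of the mapping cone of multiplication by $\tau-1$ on the free complex $C_*(Q,Q_U;\Lambda)$. This cone is quasi-isomorphic to $C_*(Q,Q_U;\Z)$, which is acyclic. In the same way $H_*(W,E_K;\Lambda)=0$. Hence $W$ is an $h$-cobordism rel boundary.

The Whitehead group of $\Z$ vanishes, and the topological $s$-cobordism theorem holds for 5-dimensional cobordisms with fundamental group $\Z$ \cite[Theorem 7.1A]{FQ}. So there is a homeomorphism $E\to E_K$ which is the identity on the boundary. Extend it over $\nu S$ by $\iota_K$. The result is a homeomorphism of $B$ which fixes $\partial B$ and takes $F\cap B$ to $F_K\cap B$. By the Alexander trick it is isotopic to the identity rel $\partial B$.
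\end{proof}

\subsection{The effect on branched covers}

Let $m\subset\Int Q_U$ be a meridian of the arc. Tying the arc into $K$ has the effect of replacing a neighborhood of $m$ by the exterior of $K$, with the longitude of $K$ glued to the meridian of $m$. Thus $E_K$ is obtained from $E$ by knot surgery on the \emph{rim torus} $S^1\times m$.

The preimage of $B_0$ in $M$ is $E\cup(S\times A)\cup E$, so it contains two copies $T_1$ and $T_2$ of the rim torus. In the decomposition \eqref{eq:M}, each is isotopic to $T=\gamma\times\alpha$, where $\alpha$ is the core circle of $A$. Let $M_K$ be the result of performing the above knot surgery on both $T_1$ and $T_2$.

\begin{lemma}\label{lem:cover}
There is a simple cover $M_K\#X_n\to X_k$ of degree $16$ branched along $F_K$.
\end{lemma}

\begin{proof}
Keep the cover \eqref{eq:cover} outside $B$, and keep its $14$ unbranched sheets over $B$. Replace the remaining component $E\cup(S\times A)\cup E$ by
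\[
E_K\cup(S\times A)\cup E_K.
\]
Map each copy of $E_K$ to $B$ by the inclusion, and map $S\times A$ by the double cover $S\times A\to\nu S$ followed by $\iota_K$. This agrees with the old cover over $\partial B$, and its branch surface is $\iota_K(F\cap B)$. The summands $X_n$ were attached away from this component, so the new total space is $M_K\#X_n$.
\end{proof}

\begin{lemma}\label{lem:essential}
The class $[T]$ is nonzero in $H_2(M;\Q)$.
\end{lemma}

\begin{proof}
The three curves used to construct $C$ meet pairwise. A loop going once around the resulting triangle gives a cycle on $C$ which crosses $\gamma$ once. The group $H_1(M_0)$ is generated by cycles on $\{a\}\times\Sigma$ and $\Sigma\times\{b\}$, and these can be chosen to lie in $C\sm\gamma$. Adding such cycles, we find a cycle $\delta$ on $C$ with $\delta\cdot\gamma=1$ which is nullhomologous in $M_0$.

Since $C$ is symplectic, $[C]$ is rationally nonzero. Its meridian is therefore rationally nullhomologous in the exterior, and
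\[
H_1(M_0\sm\Int\nu C;\Q)\cong H_1(M_0;\Q).
\]
Let $\beta$ be an arc joining the two boundary circles of $A$. Each end of $\delta\times\beta\subset C\times A$ bounds a rational 2-chain in the adjacent copy of the exterior. Adding these chains to $\delta\times\beta$ gives a rational 2-cycle whose intersection number with $T$ is $\pm1$.
\end{proof}

Let $K_j$ be the connected sum of $j$ copies of the square knot. This knot is slice, and
\[
\Delta_{K_j}(t)=(t-1+t^{-1})^{2j}.
\]
From now on we write $F_j=F_{K_j}$ and $M_j=M_{K_j}$, for $j\geq1$.

\begin{proposition}\label{prop:genus}
Let $\Gamma\subset X_k$ be a finite embedded graph, possibly empty, which is disjoint from $F\cup B$. Then
\[
4j<G_{16}(X_k\sm\Gamma,F_j)<\infty.
\]
\end{proposition}

\begin{proof}
Removing $\Gamma$ does not change the fundamental group of $X_k\sm F_j$, which is finitely generated. This proves finiteness.

Restrict the cover of Lemma~\ref{lem:cover} to $X_k\sm\Gamma$. Its total space $Z$ is the complement of a finite graph in $M_j\#X_n$. Hence $H_2(Z;\Q)$ is finite dimensional, and it maps onto
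\[
H_2(M_j\#X_n;\Q)=H_2(M_j;\Q),
\]
preserving intersection numbers. Since $b^+(M_j)>0$, we have $G(Z)<\infty$. It remains to prove that $G(Z)>4j$.

By Lemma~\ref{lem:essential} we may apply (SW3) to $T_1$ and then to $T_2$. These tori are homologous to $\pm T$ and $\Delta_{K_j}$ is symmetric, so
\[
\SW_{M_j}=\pm\SW_M\cdot\Delta_{K_j}(t^2)^2.
\]
By (SW1), the restriction of $\SW_M$ to some coset of $\Z\cdot\PD[T]$ is nonzero. Regard this restriction as a Laurent polynomial in $t$. The factor $\Delta_{K_j}(t^2)^2$ has breadth $16j$, and breadths add under multiplication. Thus $M_j$ has basic classes $c$ and $c'$ with
\[
c-c'=\ell\cdot\PD[T],\qquad \ell\geq16j.
\]

Consider any collection of closed connected surfaces with nonnegative self-intersection spanning $H_2(Z;\Q)$. The class $[T]$ is rationally nonzero in $M_j$, so some surface $P$ in the collection has $P\cdot T\neq0$.

Surgery on $n$ circles, one in each summand $S^1\times S^3$, turns $M_j\#X_n$ into $M_j$. By general position we may isotope $P$ off these circles. It then becomes an embedded surface in $M_j$ with the same genus and the corresponding homology class. If $P$ is a sphere, add a trivial handle to it. Applying (SW2) to both $c$ and $c'$ gives
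\[
16j\leq|\langle c-c',[P]\rangle|\leq2\,(2g(P)-2).
\]
Hence $g(P)\geq4j+1$. In particular $P$ was not a sphere, and $G(Z)>4j$.
\end{proof}

\section{Applications}

\subsection{Surfaces in the 4-sphere}

Recall that spinning a fibered knot with fiber $\Sigma'$ gives a fibered 2-knot, whose fiber is the punctured boundary of $\Sigma'\times D^2$ \cite{AS}. Let $\cK$ be the spin of the torus knot $T_{2,k+1}$, whose fiber has first Betti number $k$. Then $Y=S^4\sm\cK$ fibers over the circle with fiber
\[
\Phi=\#^k(S^1\times S^2)\sm\{\mathrm{pt}\}.
\]
The infinite cyclic cover of $Y$ is $\widetilde Y=\R\times\Phi$, and the covering map embeds $(0,1)\times\Phi$ in $Y$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The manifold $X_k$ is the double of $\natural^k(S^1\times B^3)$. Deleting the core graphs of the two halves leaves $\R\times\#^k(S^1\times S^2)$. Deleting in addition a line $\R\times\{\mathrm{pt}\}$ joining them leaves $\R\times\Phi$. So there is a finite graph $\Gamma\subset X_k$ with
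\[
X_k\sm\Gamma\cong\R\times\Phi=\widetilde Y.
\]
Orient $S^4$ so that this identification preserves orientation. By general position, isotope $\Gamma$ off $F\cup B$. After rescaling the $\R$ coordinate, the compact set $F\cup B$ lies in $(0,1)\times\Phi$, which embeds in $Y$.

In this way we regard $B$ and all the surfaces $F_j$ as subsets of $S^4\sm\cK$. The links $F_j\cup\cK$ agree outside $B$, and Proposition~\ref{prop:top} proves assertion (1). By construction, each $F_j$ has a lift $\widetilde F_j\subset\widetilde Y$ such that
\[
(\widetilde Y,\widetilde F_j)\cong(X_k\sm\Gamma,F_j).
\]

Suppose that there is an orientation preserving diffeomorphism between the exteriors of $F_i\cup\cK$ and $F_j\cup\cK$. Each exterior has two boundary components: one is $S^1\times S^2$, and the other is the product of a circle with a surface of genus $g\geq2$. On the latter, the diffeomorphism is isotopic to one preserving the circle fibers \cite{Wal}. We may take it to be orthogonal on each fiber, since $\mathrm{Diff}(S^1)\simeq O(2)$. It then extends over the disk bundles, giving a diffeomorphism of pairs $(Y,F_i)\to(Y,F_j)$.

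Since $H_1(Y)\cong\Z$, this map lifts to $\widetilde Y$. After composing with a deck transformation, the lift takes $\widetilde F_i$ to $\widetilde F_j$. Therefore
\[
G_{16}(X_k\sm\Gamma,F_i)=G_{16}(X_k\sm\Gamma,F_j).
\]

By Proposition~\ref{prop:genus}, these numbers are finite and tend to infinity with $j$. So the exteriors realize infinitely many oriented diffeomorphism types. Each unoriented type accounts for at most two oriented ones, so assertion (2) holds after passing to a subsequence.
\end{proof}

\begin{remark}\label{rem:connected}
The cover used in this proof has monodromy of infinite order about $\cK$ and of order two about $F_j$. Tubing the two components together makes their meridians conjugate, and this cover does not survive. We also do not know whether the surfaces $F_j$ are smoothly isotopic in $S^4$ once $\cK$ is forgotten. Either they already form infinitely many smooth isotopy classes of connected surfaces, or infinitely many of our links have smoothly isotopic components and differ only in how these are linked.
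\end{remark}

\subsection{Connected surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:two-handles}]
Write $X_k$ as the double of $H=\natural^k(S^1\times B^3)$. The set $F\cup B$ can be isotoped off the core graph of the other half, and hence into $\Int H$. There is a covering map $r\colon X_k\to X_2$ of degree $k-1$, obtained from a covering of 5-dimensional 1-handlebodies. After a generic isotopy, $r$ is injective on the core graph of $H$, and therefore on a neighborhood of it. Isotope $H$ into this neighborhood.

The surfaces $r(F_j)\subset X_2$ are now embedded and connected. By Proposition~\ref{prop:top}, they are related by topological isotopies supported in $r(B)$.

For a closed surface $P\subset X_2$, consider all connected covering spaces $W\to X_2$ of degree $k-1$, and all components $P'$ of the preimage of $P$. There are finitely many such pairs $(W,P')$. The maximum of $G_{16}(W,P')$ over them is thus a finite invariant of $(X_2,P)$ under orientation preserving diffeomorphisms.

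For $P=r(F_j)$, one of these pairs is $(X_k,F_j)$. By Proposition~\ref{prop:genus} with $\Gamma=\varnothing$, the invariant exceeds $4j$. As before, a subsequence of the pairs $(X_2,r(F_j))$ is pairwise non-diffeomorphic.
\end{proof}

\subsection{Surfaces in the 4-ball}

\begin{proof}[Proof of Corollary~\ref{cor:ball}]
Take the links of Theorem~\ref{thm:main}. Choose an arc in $S^4\sm B$ from $F_1$ to $\cK$ whose interior misses both. A small regular neighborhood of this arc is a ball $D$, disjoint from $B$, which meets every link $F_j\cup\cK$ in the same trivial pair of disks.

Removing $\Int D$ leaves surfaces in $B^4$ bounded by the two-component unlink. Each is the disjoint union of a disk and a once-punctured surface of genus $g$. The topological isotopies are supported in $B$, so they fix the boundary. A smooth isotopy rel boundary between two of these surfaces would extend over $D$ by the identity, contradicting Theorem~\ref{thm:main}.
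\end{proof}

\end{document}
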